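\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title{Constant Margulis functions without local symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$ with negative sectional curvature, and let $B(x,R)$ be the ball of radius $R$ about a point $x$ of the universal cover $\tM$. Its volume grows at an exponential rate $h>0$, the volume entropy \cite{manning}. Margulis \cite{margulis} proved that the following finer limit also exists and is positive.

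\begin{definition}
The {\it Margulis function} of $g$ is
$$
c_g(x)=\lim_{R\to+\infty}\frac{\Vol_g(B(x,R))}{e^{hR}}.
$$
It is invariant under the covering group, and so defines a function on $M$.
\end{definition}

This function governs the other asymptotic formulae of the subject as well. The number of geodesic arcs of length at most $R$ from $x$ to $y$ is asymptotic to a fixed multiple of $c_g(x)c_g(y)e^{hR}$, and large balls, projected to $M$, become distributed in proportion to $c_g\,d\Vol_g$. Colognese and Pollicott \cite{cp,cp2} obtained analogous formulae for translation surfaces, and remarked that the constant in the volume asymptotic typically varies with the centre. Our subject is the question of when it does not.

For a locally symmetric metric, $c_g$ is clearly constant. It follows from work of Knieper \cite{knieper} and Yue \cite{yue1,yue2} that $c_g$ is always smooth, and that on a surface it is constant only if the curvature is constant. The proof rests on Katok's entropy rigidity theorem \cite{katok}, and Wu \cite{wu} has since extended the result beyond negative curvature. As far as we know, the corresponding question in higher dimensions has remained open since the 1990s:
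\begin{quote}
{\it If the Margulis function is constant, must $g$ be locally symmetric?}
\end{quote}
Neighbouring questions have positive answers. The metric is locally symmetric if its horospheres have constant mean curvature \cite{fl,bfl,bcg}. The same conclusion has recently been announced when the Liouville measure has maximal entropy \cite{openai}, following a local result of Humbert \cite{humbert}.

We show that the answer is negative in every dimension $n\geq3$. In fact, every sufficiently pinched metric with bounded derivatives of curvature is conformal to a smooth negatively curved metric whose Margulis function is constant. More generally, the Margulis function can be made proportional to any prescribed slowly varying function (Theorem \ref{main}). Hence every closed hyperbolic manifold of dimension at least three carries counterexamples (Corollary \ref{cor1}). The pinching needed does not depend on the manifold, so there are also counterexamples on manifolds which admit no metric of constant curvature (Corollary \ref{cor2}). In the last section we check that on a translation surface, by contrast, the Margulis function is never constant (Proposition \ref{trans}).

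\section{Pinched metrics}

In this section we state the results and fix the notation.

Let $M$ be a closed connected manifold of dimension $n\geq2$, with a smooth metric $g_0$ and a smooth function $\psi:M\to\mathbb R$. Unless they carry a subscript, the connection $\nabla$, the Laplacian $\Delta=\operatorname{tr}\nabla^2$, the curvature tensor $\Rm$, norms of tensors and the volume element $dx$ are those of $g_0$. We write $\|f\|_{C^l}=\max_{0\leq j\leq l}\sup|\nabla^jf|$.

\bigskip
\noindent
{\bf Metric Hypotheses.} Given $\epsilon>0$, $\Lambda\geq1$ and $L\in\mathbb N$, we consider the following conditions:
\begin{enumerate}
\item[(H1)] the sectional curvatures of $g_0$ lie in $[-1-\epsilon,-1+\epsilon]$;
\item[(H2)] $|\nabla\psi|\leq\epsilon$ and $|\nabla^2\psi|\leq\epsilon$; and
\item[(H3)] $|\nabla^j\Rm|\leq\Lambda$ and $|\nabla^j\psi|\leq\Lambda$ for $1\leq j\leq L$.
\end{enumerate}
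No assumption is made on the volume, diameter or injectivity radius of $M$.

\begin{thm}\label{main}
For each $n\geq2$ there is an $L=L(n)$ such that, for each $\Lambda\geq 1$, there are constants $\epsilon_0, C>0$ depending only on $n$ and $\Lambda$ with the following property. If (H1)--(H3) hold with $\epsilon\leq\epsilon_0$, then there is a positive function $f\in C^\infty(M)$ with $\|f-1\|_{C^3}\leq C\epsilon^{5/6}$ such that $g=fg_0$ is negatively curved and $c_g$ is a constant multiple of $e^{\psi}$.
\end{thm}

The case $\psi=0$ has the following two consequences.

\begin{cor}\label{cor1}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$. Every smooth metric $g_0$ in some $C^{L+2}$ neighbourhood of the hyperbolic metric is conformal to a smooth negatively curved metric $g$ with constant Margulis function. For an open and dense set of such $g_0$, the metric $g$ is not locally symmetric.
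\end{cor}

\begin{cor}\label{cor2}
For each $n\geq2$ there is an $\epsilon_1>0$ such that every closed $n$-manifold with a metric of sectional curvature in $[-1-\epsilon_1,-1+\epsilon_1]$ has a smooth negatively curved metric with constant Margulis function. In particular, for each $n\geq4$ such metrics exist on closed $n$-manifolds which admit no metric of constant curvature.
\end{cor}

At a hyperbolic metric, the linearisation of $f\mapsto\log c_{fg_0}$ is, modulo constants, a multiple of the X-ray operator studied by Guillarmou \cite{guillarmou}, which is elliptic of order $-1$. At other metrics the average over directions in this operator is taken with respect to a measure which is typically singular, and this obstructs a direct use of the implicit function theorem. We therefore regularise the equation and apply a fixed point theorem. Two a priori estimates are needed. The first, for the oscillation of $f$, comes from a maximum principle (Section 4). The second, for the derivatives of $f$, comes from the convexity of horospheres (Section 5). Both use the information on Patterson--Sullivan measures obtained in the next section.

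We assume (H1) and (H2) from now on.

\begin{definition}
A function $f\in C^3(M)$ is {\it admissible} if
$$\eta:=\epsilon+\|f-1\|_{C^3}<\eta_0.$$
Here $\eta_0>0$ is a small constant depending only on $n$, which will be decreased finitely many times.
\end{definition}

For admissible $f$ we write $g=fg_0$, and denote its distance on $\tM$ by $d$ and its entropy by $h$. The sectional curvatures of $g$ are $-1+O(\eta)$, so $h=n-1+O(\eta)$ by volume comparison. Here, and throughout Sections 3 and 4, the constants $C$ and those implied by $O(\cdot)$ depend only on $n$.

\section{Measures at infinity}

Let $f$ be admissible, let $\Gamma=\pi_1(M)$, and let $\partial\tM$ be the boundary at infinity, which does not depend on $f$. For $\xi\in\partial\tM$ let $b_\xi$ be the Busemann function of $g$ at $\xi$. It is defined up to an additive constant, and its $g$-gradient is the unit vector pointing away from $\xi$. We need three standard facts.

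\begin{enumerate}
\item[(a)] If $f$ is smooth then so is each $b_\xi$, and for $j\geq1$ the derivative $\nabla^jb_\xi(x)$ is continuous in $(x,\xi)$. This follows from the stable manifold theorem \cite{hps}. These derivatives are $\Gamma$-invariant and hence bounded. Moreover, by comparison \cite{hih},
\begin{equation}\label{hess}
\nabla_g^2b_\xi=g-db_\xi\otimes db_\xi+O(\eta),
\end{equation}
and the gradient of $b_\xi$ lies in the kernel of $\nabla^2_gb_\xi$.

\item[(b)] Up to a common scalar, there is a unique family $(\mu_x)_{x\in\tM}$ of finite non-zero measures on $\partial\tM$ such that
$$
\gamma_*\mu_x=\mu_{\gamma x}\quad(\gamma\in\Gamma),\qquad
\frac{d\mu_y}{d\mu_x}(\xi)=e^{-h(b_\xi(y)-b_\xi(x))}.
$$
These are the Patterson--Sullivan measures \cite[Chapter 1]{roblin}. We write
$$u(x)=u_f(x)=\mu_x(\partial\tM)\quad\hbox{and}\quad\bar\mu_x=\mu_x/u(x).$$

\item[(c)] There is a constant $\kappa>0$ such that, for all $x,y\in\tM$,
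$$\#\{\gamma\in\Gamma: d(x,\gamma y)\leq R\}\sim\kappa\,u(x)u(y)e^{hR}\quad\hbox{as }R\to+\infty$$
(see \cite[Chapter 4]{roblin}).
\end{enumerate}

Integrating (c) over $y$ in a bounded fundamental domain, and using dominated convergence, shows that $c_g$ is a constant multiple of $u$. Our task is therefore to make $\log u_f-\psi$ constant. When $f$ is smooth, (a) and (b) show that $u$ is smooth and can be differentiated under the integral sign.

Given $x\in\tM$, we identify $\partial\tM$ with the $g$-unit sphere $S_x\subset T_x\tM$ by means of the geodesic rays from $x$. Let $\lambda$ be the rotation invariant probability measure on $S_x$. The next lemma shows that bounds on $u$ force $\bar\mu_x$ to resemble $\lambda$.

\begin{lemma}\label{measures}
Let $f$ be smooth and admissible, and let $x\in\tM$.
\begin{enumerate}
\item[(i)] Suppose that $u(y)\leq u(x)e^{2\eta d(x,y)}$ for all $y$, or that $u(y)\geq u(x)e^{-2\eta d(x,y)}$ for all $y$. Then every Lipschitz function $Q$ on $S_x$ satisfies
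$$
\Big|\int Q\,d\bar\mu_x-\int Q\,d\lambda\Big|\leq C\eta^{1/2}\big(\sup|Q|+\operatorname{Lip}Q\big).
$$
\item[(ii)] Suppose that $|d\log u|_g\leq1/20$ everywhere. Then for all $e\in S_x$ and $0<\delta\leq\delta_0$, where $\delta_0\in(0,1)$ depends only on $n$,
$$
\bar\mu_x\{v\in S_x:|g(v,e)|\leq\delta\}\geq\delta^{3/2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v,w\in S_x$ make an angle $\alpha$, and put
$$G(s)=\log\big(e^s\sin^2(\alpha/2)+e^{-s}\cos^2(\alpha/2)\big).$$
In constant curvature $-a^2$, the difference $b_w(\exp_xRv)-b_w(x)$ equals $G(aR)/a$. By triangle comparison, its value for $g$ lies between two such expressions with $a=1+O(\eta)$. Since $G$ is $1$-Lipschitz and $G(0)=0$, this value is $G(R)+O(\eta R)$.

The function $P_R(v,w)=e^{-(n-1)G(R)}$ is the Poisson kernel of hyperbolic space, and $\int P_R(v,w)\,d\lambda(v)=1$. Thus
$$p_R(v)=\int P_R(v,w)\,d\bar\mu_x(w)$$
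is a probability density with respect to $\lambda$. By (b), and because $h=n-1+O(\eta)$,
\begin{equation}\label{poisson}
p_R(v)=e^{O(\eta R)}\,\frac{u(\exp_xRv)}{u(x)}.
\end{equation}
Also, the bound $P_R\leq(e^R\sin^2(\alpha/2))^{1-n}$ gives, for $e^{-R}\leq\delta$,
\begin{equation}\label{tail}
\int_{\{v\,:\,\angle(v,w)\geq\delta\}}P_R(v,w)\,d\lambda(v)\leq C(e^{-R}/\delta)^{n-1}\leq Ce^{-R}/\delta.
\end{equation}

For (i), take $R=\log(1/\eta)$. By (\ref{poisson}), either $p_R\leq1+C\eta R$ everywhere or $p_R\geq1-C\eta R$ everywhere. Since $p_R-1$ has integral zero, in both cases $\int|p_R-1|\,d\lambda\leq C\eta R\leq C\eta^{1/2}$. On the other hand, (\ref{tail}) with $\delta=\eta^{1/2}$ shows that $\int Qp_R\,d\lambda$ differs from $\int Q\,d\bar\mu_x$ by at most $\eta^{1/2}\operatorname{Lip}Q+C\eta^{1/2}\sup|Q|$. This proves (i).

For (ii), denote the set in the statement by $E_\delta$ and take $R=3\log(1/\delta)$. If $\eta_0$ is small then (\ref{poisson}) gives $p_R\geq e^{-R/12}=\delta^{1/4}$. A vector outside $E_\delta$ makes an angle of at least $\delta/2$ with each vector of $E_{\delta/2}$. Hence, by (\ref{tail}),
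$$
C^{-1}\delta^{5/4}\leq\int_{E_{\delta/2}}p_R\,d\lambda\leq\bar\mu_x(E_\delta)+C\delta^2,
$$
and (ii) follows for small $\delta$.
\end{proof}

\section{Oscillation estimates}

We will approach the equation $\log u_f-\psi=\hbox{constant}$ through the family
\begin{equation}\label{E}
\log u_f-\psi=\theta\,(f-\epsilon^2\Delta f)+\hbox{constant},\qquad\theta\geq0.
\end{equation}
The term $\theta f$ places the extrema of $f$ essentially at those of $\log u_f-\psi$, where Lemma \ref{measures}(i) applies. The term involving $\Delta f$ will provide compactness in Section 6. This section is devoted to the following bound, which is uniform in $\theta$.

\begin{prop}\label{osc}
If $f$ is smooth and admissible, and solves (\ref{E}) for some $\theta\geq0$, then
$$\max f-\min f\leq C(\epsilon+\eta^{3/2}).$$
\end{prop}

Write $f=e^{2\phi}$. The function $\phi$ and its first three derivatives with respect to $g$ are $O(\eta)$. For a $g$-unit vector $v$, let $\gamma_v$ be the $g$-geodesic with initial velocity $v$, and define
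$$
q(v)=\Delta_g\phi+(n-2)\nabla_g^2\phi(v,v)-2(n-1)\phi,\qquad
Q(v)=\int_0^\infty e^{-2t}q(\dot\gamma_v(t))\,dt.
$$
We first show that $Q$ describes the mean curvature of horospheres to first order.

\begin{lemma}\label{riccati}
If $v\in S_x$ points towards $\xi$, then
$$\Delta_gb_\xi(x)=n-1+Q(v)+O(\epsilon+\eta^2).$$
Moreover, $\sup|Q|+\operatorname{Lip}Q\leq C\eta$ on each sphere $S_x$.
\end{lemma}

\begin{proof}
Since $g_0=e^{-2\phi}g$, we have
$$
\Ric_{g_0}=\Ric_g+(n-2)(\nabla_g^2\phi+d\phi\otimes d\phi)+(\Delta_g\phi-(n-2)|d\phi|_g^2)\,g.
$$
By (H1), $\Ric_{g_0}(v,v)=-(n-1)e^{-2\phi}+O(\epsilon)$. Therefore
$$\Ric_g(v,v)=-(n-1)-q(v)+O(\epsilon+\eta^2).$$
Let $z(t)=\Delta_gb_\xi(\gamma_v(t))-(n-1)$. By (\ref{hess}), $\nabla_g^2b_\xi$ has one zero eigenvalue and $n-1$ eigenvalues equal to $1+O(\eta)$, so $|\nabla_g^2b_\xi|_g^2=n-1+2z+O(\eta^2)$ along $\gamma_v$. The trace of the Riccati equation now reads
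$$
z'=|\nabla_g^2b_\xi|_g^2+\Ric_g(\dot\gamma_v,\dot\gamma_v)=2z-q(\dot\gamma_v)+O(\epsilon+\eta^2).
$$
As $z$ is bounded, multiplying by $e^{-2t}$ and integrating over $[0,\infty)$ gives the first claim.

The function $q$ has $C^1$ norm $O(\eta)$ on the unit tangent bundle. A Jacobi field with $J(0)=0$ and $|J'(0)|_g=1$ satisfies $|J(t)|_g+|J'(t)|_g\leq Ce^{3t/2}$. The second claim follows by differentiating under the integral defining $Q$.
\end{proof}

The average of $Q$ over a sphere is given by an operator with a maximum principle.

\begin{lemma}\label{levy}
Fix $x\in\tM$ and let $\Phi(t)=\int_{S_x}\big(\phi(\gamma_v(t))-\phi(x)\big)\,d\lambda(v)$. Then $|\Phi(t)|\leq Ct^2$ and
$$
\frac1{n-1}\int_{S_x}Q\,d\lambda=-\phi(x)+\int_0^\infty\frac{\Phi(t)}{\sinh^2t}\,dt+O(\eta^2).
$$
\end{lemma}

\begin{proof}
We have $\Phi(0)=\Phi'(0)=0$, and $\Phi$, $\Phi'$ and $\Phi''$ are $O(\eta)$. This gives the bound on $\Phi$.

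In geodesic polar coordinates for $g$ about $x$, let $A(t,v)$ be the volume density and let $\Delta_t$ be the Laplacian of the sphere of radius $t$. Then
$$\Delta_g\phi=\partial_t^2\phi+(\partial_t\log A)\,\partial_t\phi+\Delta_t\phi.$$
By comparison, $\partial_t\log A=(n-1)\coth t+O(\eta)$ and $A=e^{O(\eta t)}\sinh^{n-1}t$. In particular, $|\Delta_t\phi|\leq C\eta\coth t$. The divergence theorem gives $\int(\Delta_t\phi)A\,d\lambda=0$, so
$$
\Big|\int\Delta_t\phi\,d\lambda\Big|
=\Big|\int\Delta_t\phi\,\Big(1-\frac{A}{\sinh^{n-1}t}\Big)d\lambda\Big|
\leq C\eta^2\,t\,e^{C\eta t}\coth t\leq C\eta^2e^t.
$$
Since $\nabla_g^2\phi(\dot\gamma_v,\dot\gamma_v)=\partial_t^2\phi$, it follows that
$$
\frac1{n-1}\int Q\,d\lambda=\int_0^\infty e^{-2t}\big(\Phi''+\Phi'\coth t-2\Phi-2\phi(x)\big)\,dt+O(\eta^2).
$$
We integrate by parts to remove the derivatives from $\Phi$. There are no boundary terms, and the resulting coefficient of $\Phi(t)$ is
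$$
e^{-2t}\Big(2+2\coth t+\frac1{\sinh^2t}\Big)=\frac{e^{-2t}(\cosh2t+\sinh2t)}{\sinh^2t}=\frac1{\sinh^2t},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{osc}]
Differentiating $u$ twice gives the identity (cf.\ \cite{yue2})
\begin{equation}\label{yue}
\frac{\Delta_gu(x)}{u(x)}=h^2-h\int\Delta_gb_\xi(x)\,d\bar\mu_x(\xi).
\end{equation}
Let $x_+$ be a point where $f-\epsilon^2\Delta f$ is largest. By (\ref{E}), $\log u-\psi$ is also largest there. This has two consequences, in view of (H2). First, $d\log u=d\psi$ and $\Delta_g\log u\leq\Delta_g\psi$ at $x_+$, so the left side of (\ref{yue}) is at most $C\epsilon$ at this point. Second, $u(y)\leq u(x_+)e^{2\epsilon d(x_+,y)}$ for all $y$, so Lemma \ref{measures}(i) applies at $x_+$. Combining these facts with Lemmas \ref{riccati} and \ref{levy}, we obtain
$$
\frac h{n-1}\leq1-\phi(x_+)+\int_0^\infty\frac{\Phi(t)}{\sinh^2t}\,dt+C(\epsilon+\eta^{3/2}),
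$$
where $\Phi$ is formed at $x_+$.

Since $\Delta f=O(1)$, the choice of $x_+$ implies that $\max\phi\leq\phi(x_+)+C\epsilon^2$. Thus $\Phi(t)\leq C\min(\epsilon^2,t^2)$, and the integral above is at most $C\epsilon$. We conclude that
$$\frac h{n-1}\leq1-\max\phi+C(\epsilon+\eta^{3/2}).$$
At a point where $f-\epsilon^2\Delta f$ is smallest, the same argument, using the other alternative in Lemma \ref{measures}(i), gives
$$\frac h{n-1}\geq1-\min\phi-C(\epsilon+\eta^{3/2}).$$
Subtracting these inequalities completes the proof.
\end{proof}

\section{Derivative estimates}

The error $\eta^{3/2}$ in Proposition \ref{osc} involves three derivatives of $f$. To absorb it we need bounds on higher derivatives which are uniform in $\theta$ and $\epsilon$. Let
$$\Lambda_l=1+\max_{1\leq j\leq l}\sup\big(|\nabla^j\Rm|+|\nabla^j\psi|\big).$$

\begin{prop}\label{smooth}
There is an integer $m_0=m_0(n)\geq4$ with the following property. Let $f$ be smooth and admissible, with $\|f\|_{C^{m_0}}\leq2$, and suppose that $f$ solves (\ref{E}) for some $\theta\geq0$. Then, for every $l$, $\|f\|_{C^l}$ is bounded in terms of $n$, $l$ and $\Lambda_{2l}$ only.
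\end{prop}

The proof is an energy estimate in which each differentiation contributes a positive term. For related uses of this principle together with elliptic regularisation, see \cite{kn,kato}.

We now differentiate with respect to $g_0$, always keeping $\xi$ fixed. Write $b=b_\xi$, $Y=\nabla b$ and $H=\nabla^2b$. Since $|db|_g=1$, and by (\ref{hess}), we have
\begin{equation}\label{eikonal}
|\nabla b|^2=f,\qquad|H|\leq n,\qquad H\geq\tfrac12g_0-db\otimes db.
\end{equation}
For $l\geq3$, let $\mathcal E_l$ be the sum of the products $|\nabla^ib|\,|\nabla^{j}b|$ with $1\leq i,j\leq l-1$ and $i+j\leq l+2$.

\begin{lemma}\label{pointwise}
Let $f$ be smooth and admissible, let $l\geq3$ and let $T=\nabla^lb$. Then
\begin{equation}\label{transport}
\big|\nabla_Y\nabla^{l-1}b-\tfrac12\nabla^{l-1}f\big|\leq C\mathcal E_l
\end{equation}
and
\begin{equation}\label{positive}
\langle\nabla^lf,T\rangle\geq Y(|T|^2)+(l-1)|T|^2-C\big(|\nabla^{l-1}f|^2+\mathcal E_l^2\big),
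\end{equation}
where $C$ depends only on $n$, $l$ and $\Lambda_l$.
\end{lemma}

\begin{proof}
Let $\iota_jT$ be the contraction of $Y$ with the $j$th index of $T$, and let $H_jT$ be the result of applying the endomorphism $H$ to that index. Differentiate the identity $f=|\nabla b|^2$ first $l-1$ times and then $l$ times. The Leibniz rule gives
$$
\tfrac12\nabla^{l-1}f=\iota_jT+O(\mathcal E_l)\quad(1\leq j\leq l),\qquad
\tfrac12\nabla^lf=\nabla_YT+\sum_{j=1}^lH_jT+O(\mathcal E_l).
$$
Here we have reordered covariant derivatives. Doing so produces curvature terms in which the order of the derivative of $b$ drops by at least two, and these are $O(\mathcal E_l)$.

The first identity with $j=1$ is (\ref{transport}). By (\ref{eikonal}),
$$\langle H_jT,T\rangle\geq\tfrac12|T|^2-|\iota_jT|^2.$$
To obtain (\ref{positive}), take the inner product of the second identity with $2T$, estimate $|\iota_jT|$ by the first identity, and use $C\mathcal E_l|T|\leq|T|^2+C^2\mathcal E_l^2$.
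\end{proof}

\begin{lemma}\label{sup}
Let $f$ be smooth and admissible and let $l\geq1$. Then $|\nabla^lb|$ and $|\nabla^l\log u|$ are bounded in terms of $n$, $l$, $\Lambda_l$ and $\|f\|_{C^l}$.
\end{lemma}

\begin{proof}
For $l\leq2$ the bound on $\nabla^lb$ is contained in (\ref{eikonal}). For $l\geq3$ we use induction, so that $\mathcal E_l$ is already bounded. The function $|T|^2$ is continuous and $\Gamma$-invariant on $\tM\times\partial\tM$, so it attains a maximum. There $Y(|T|^2)=0$, and (\ref{positive}) gives $|T|^2\leq C|T|+C$. The bound for $\log u$ follows by differentiating under the integral sign.
\end{proof}

We next introduce a weighted measure, which makes our estimates independent of the size of $M$. Fix any $o\in\tM$, let $\omega(x)=(\cosh d_{g_0}(o,x))^{-2n}$, and define
$$d\nu(x,\xi)=\omega(x)\,d\bar\mu_x(\xi)\,dx$$
on $\tM\times\partial\tM$. Its total mass is bounded in terms of $n$. We write $\|\cdot\|$ for the norm of $L^2(\nu)$, which for tensors independent of $\xi$ is the norm of $L^2(\omega\,dx)$.

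The density of $\nu$ with respect to $d\bar\mu_o(\xi)\,dx$ is $\omega(x)e^{-h(b_\xi(x)-b_\xi(o))}u(o)/u(x)$. The gradient in $x$ of its logarithm is bounded in terms of $n$. Consequently, if $V$ is a vector field on $\tM$ depending continuously on $\xi$, with $V$ and $\operatorname{div}V$ bounded, integration by parts gives
\begin{equation}\label{parts}
\Big|\int\operatorname{div}V\,d\nu\Big|\leq C(n)\int|V|\,d\nu.
\end{equation}
(There is no contribution from infinity, since $\nu$ is finite.) Taking $V=|T|^2Y$, where $T=\nabla^lb$, we find that
\begin{equation}\label{drift}
\Big|\int Y(|T|^2)\,d\nu\Big|\leq C_0\|T\|^2,
\end{equation}
where $C_0$ depends on $n$ but not on $l$. We fix an integer $m_0$ such that
$$m_0>4+n/2\quad\hbox{and}\quad2m_0\geq C_0+4.$$

Put $\beta_l=\sum_{j=1}^l\|\nabla^jb\|$ and $F_l=\sum_{j=1}^l\|\nabla^jf\|$. These are finite when $f$ is smooth, by fact (a). If $Z$ is one of the tensors $\nabla^jb$ or $\nabla^jf$, then (\ref{parts}) with $V=\nabla|Z|^2$ gives $\|\nabla Z\|^2\leq C\|Z\|(\|\nabla^2Z\|+\|\nabla Z\|)$. By the usual induction we obtain, for all $l\geq2$ and $s>0$,
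\begin{equation}\label{interp}
\beta_{l-1}\leq s\|\nabla^lb\|+C(n,l,s),\qquad F_{l-1}\leq s\|\nabla^lf\|+C(n,l,s).
\end{equation}

For the rest of this section, $f$ is a smooth admissible solution of (\ref{E}) with $\|f\|_{C^m}\leq K$, for some $m\geq m_0$. We set
$$N=2m-2\quad\hbox{and}\quad T=\nabla^Nb,$$
and allow constants $C$ to depend on $n$, $m$, $K$ and $\Lambda_{2m}$. By Lemma \ref{sup}, $|\nabla^jb|\leq C$ for $1\leq j\leq m$. Each product in $\mathcal E_N$ has a factor of order at most $m$, and so
\begin{equation}\label{remainder}
\|\mathcal E_N\|\leq C\beta_{N-1}.
\end{equation}

\begin{lemma}\label{energy}
We have $\|T\|^2+\theta\|\nabla^Nf\|^2\leq C(1+\theta+F_{N-1}^2)$.
\end{lemma}

\begin{proof}
We estimate $I=\int\langle\nabla^Nf,T\rangle\,d\nu$ in two ways. Since $N-1-C_0\geq1$, integrating (\ref{positive}) and using (\ref{drift}) and (\ref{remainder}) gives
\begin{equation}\label{lower}
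I\geq\|T\|^2-C(F_{N-1}^2+\beta_{N-1}^2).
\end{equation}

For an upper bound, write $[Z](x)=\int Z(x,\xi)\,d\bar\mu_x(\xi)$. Then
$$
\nabla\log u=-h[\nabla b],\qquad\nabla[Z]=[\nabla Z]-h[\nabla b\otimes Z]+h[\nabla b]\otimes[Z].
$$
It follows by induction that
$$\nabla^N\log u=-h[T]+S,$$
where $S$ is a linear combination, with bounded coefficients, of products of averages of products of derivatives of $b$. Each term of $S$ contains at least two such derivatives, and their orders are positive and add up to $N$. The same is true of $\nabla S$, with $N+1$ in place of $N$. In each term, therefore, all the orders are at most $N$, and at most one of them exceeds $m$. Thus $\|S\|+\|\nabla S\|\leq C\beta_N$.

Using the equation (\ref{E}), we can now write
$$
hI=\int\langle\nabla^Nf,\,S-\nabla^N\psi\rangle\,\omega\,dx-\theta\|\nabla^Nf\|^2+\theta\epsilon^2\int\langle\nabla^Nf,\nabla^N\Delta f\rangle\,\omega\,dx.
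$$
After one integration by parts, the first integral is at most $CF_{N-1}(1+\beta_N)$. In the last integral we commute $\nabla^N$ with $\Delta$ and integrate by parts. This shows that it is at most
$$-\tfrac12\|\nabla^{N+1}f\|^2+CF_N^2,$$
which is at most $C$ by (\ref{interp}). Since $\epsilon\leq1$, we obtain
$$hI\leq CF_{N-1}(1+\beta_N)-\theta\|\nabla^Nf\|^2+C\theta.$$
Comparing with (\ref{lower}), and recalling that $h=n-1+O(\eta)$,
$$
\|T\|^2+\theta\|\nabla^Nf\|^2\leq C\big(1+\theta+F_{N-1}^2+\beta_{N-1}^2+F_{N-1}\|T\|\big).
$$
The last two terms are dealt with by (\ref{interp}) and Young's inequality, absorbing a small multiple of $\|T\|^2$ into the left side.
\end{proof}

The identity $f=|\nabla b|^2$ alone gives only $F_{N-1}\leq C\beta_N$, which is too weak to exploit Lemma \ref{energy} for small $\theta$. However, $f$ does not depend on $\xi$, so at each frequency we are free to use those $\xi$ for which $Y$ is almost perpendicular to that frequency. The argument is modelled on the velocity averaging lemma of \cite{glps}, although we need a lower bound, rather than an upper bound, on the measure of this set of directions.

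\begin{lemma}\label{average}
If $\theta\leq1$ then, for $0<\delta\leq\delta_0$,
$$\|\nabla^{N-1}f\|^2\leq C\delta^{1/2}\|T\|^2+C\delta^{-7/2}\beta_{N-1}^2,$$
where $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
By (\ref{E}), $|\nabla\log u|\leq|\nabla\psi|+|\nabla f|+|\nabla\Delta f|\leq C(n)\eta$. Hence Lemma \ref{measures}(ii) applies at every point, provided that $\eta_0$ is small.

Fix $x_0\in\tM$ and let $U'\subset U$ be the $g_0$-balls about $x_0$ of radii $\delta$ and $2\delta$. We work with components of tensors in $g_0$-normal coordinates on $U$, where the Christoffel symbols are bounded by $C$. Choose a smooth function $0\leq\chi\leq1$, supported in $U$ and equal to $1$ on $U'$, with $|\nabla\chi|\leq C/\delta$. Put $W_\xi=\nabla^{N-1}b_\xi$ and $Z=\frac12\nabla^{N-1}f$, and let $Y_\xi^0\in\mathbb R^n$ be the value of $\nabla b_\xi$ at $x_0$. By (\ref{eikonal}), $|\nabla b_\xi-Y_\xi^0|\leq C\delta$ on $U$. Therefore (\ref{transport}) gives, for every $\xi$,
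$$
\chi Z=Y_\xi^0\cdot\partial(\chi W_\xi)+G_\xi,\qquad|G_\xi|\leq C\big(\delta|T|+\delta^{-1}|W_\xi|+\mathcal E_N\big),
$$
with $G_\xi$ supported in $U$.

Take Fourier transforms and fix a frequency $\zeta\in\mathbb R^n\setminus\{0\}$. The vector $-Y^0_\xi$ points towards $\xi$ and has length at most $2$, and $g$ and $g_0$ measure the same angles. By Lemma \ref{measures}(ii), the set of $\xi$ with $|Y_\xi^0\cdot\zeta|\leq2\delta|\zeta|$ has $\bar\mu_{x_0}$-measure at least $\delta^{3/2}$. Integrating over this set, we get
$$
\delta^{3/2}|\widehat{\chi Z}(\zeta)|^2\leq\int\Big(8\delta^2|\zeta|^2|\widehat{\chi W_\xi}(\zeta)|^2+2|\widehat{G_\xi}(\zeta)|^2\Big)\,d\bar\mu_{x_0}(\xi).
$$
Integration in $\zeta$ and Plancherel's theorem then give
$$
\delta^{3/2}\int_{U'}|Z|^2\,dx\leq C\int\!\!\int_U\big(\delta^2|T|^2+\delta^{-2}|W_\xi|^2+\mathcal E_N^2\big)\,dx\,d\bar\mu_{x_0}(\xi).
$$
For $x\in U$, the measures $\omega(x)\bar\mu_x$ and $\omega(x_0)\bar\mu_{x_0}$ are comparable, with constants depending only on $n$. We multiply by $\omega(x_0)$ and sum over $x_0$ in a maximal $\delta$-separated subset of $(\tM,g_0)$. The balls $U'$ cover $\tM$, and the balls $U$ have multiplicity bounded in terms of $n$. The result now follows from (\ref{remainder}).
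\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
By induction on $m\geq m_0$, it is enough to show that $\|f\|_{C^m}\leq K$ implies $\|f\|_{C^{m+1}}\leq C$. We first claim that $F_{N-1}\leq C$.

If $\theta\geq1$, dividing Lemma \ref{energy} by $\theta$ gives $\|\nabla^Nf\|^2\leq C(1+F_{N-1}^2)$, and the claim follows from (\ref{interp}).

Suppose that $\theta\leq1$. By (\ref{interp}), $F_{N-1}\leq2\|\nabla^{N-1}f\|+C$. Lemmas \ref{energy} and \ref{average} therefore give
$$
\|T\|^2+F_{N-1}^2\leq C+C\delta^{1/2}\|T\|^2+C\delta^{-7/2}\beta_{N-1}^2.
$$
Fix $\delta$ so that the second term on the right is at most $\frac14\|T\|^2$. By (\ref{interp}), the third is then at most $\frac14\|T\|^2+C$, and the claim follows.

We have thus bounded the Sobolev norm of $f$ of order $N-1=2m-3$ on the unit ball about $o$. Since $2m-3>m+1+n/2$, the Sobolev embedding theorem bounds $|\nabla^{m+1}f(o)|$. The embedding constant is uniform, because $\tM$ has infinite injectivity radius and its curvature and the relevant derivatives are bounded. As $o$ was arbitrary, the proof is complete.
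\end{proof}

\section{Proof of Theorem \ref{main}}

Let $L=12m_0$ and assume (H1)--(H3). Fix $x_*\in M$, and normalise the Patterson--Sullivan measures by $u_f(x_*)=1$. We first combine our two estimates by interpolation, in the manner of \cite{gl}.

\begin{lemma}\label{apriori}
There are constants $r\in(0,1)$ and $\epsilon_0,C_1>0$, depending only on $n$ and $\Lambda$, such that the following holds for $\epsilon\leq\epsilon_0$. Every $f$ with $\|f-1\|_{C^{m_0}}\leq r$ is admissible. If such an $f$ is smooth, satisfies $f(x_*)=1$ and solves (\ref{E}) for some $\theta\geq0$, then
$$\|f-1\|_{C^{m_0}}\leq2C_1\epsilon^{5/6}<r.$$
\end{lemma}

\begin{proof}
We take $r,\epsilon_0\leq\eta_0/3$, which ensures admissibility. Let $\rho=\|f-1\|_{C^{m_0}}$. Proposition \ref{osc} gives $\|f-1\|_{C^0}\leq C(\epsilon+\rho^{3/2})$, and Proposition \ref{smooth} bounds $\|f-1\|_{C^{6m_0}}$ in terms of $n$ and $\Lambda$.

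Landau's inequality, applied along geodesics in a parallel frame, shows that every tensor $Z$ on $M$ satisfies $\sup|\nabla Z|^2\leq C\sup|Z|\sup|\nabla^2Z|$, with $C$ depending only on $n$ and the rank of $Z$. Iterating this,
$$
\rho\leq C\|f-1\|_{C^0}^{5/6}\,\|f-1\|_{C^{6m_0}}^{1/6}\leq C_1(\epsilon^{5/6}+\rho^{5/4}),
$$
where $C_1=C_1(n,\Lambda)$. It remains to choose $r$ with $C_1r^{1/4}\leq1/2$, and then $\epsilon_0$ with $2C_1\epsilon_0^{5/6}<r$.
\end{proof}

We need only the following qualitative information about the dependence of $u_f$ on $f$.

\begin{lemma}\label{continuity}
The map $f\mapsto\log u_f$ is continuous from the admissible functions, with the $C^3$ topology, to $C^0(M)$. For each $m\geq3$, it takes any set of admissible functions which is bounded in $C^m(M)$ to a bounded subset of $C^{m-1,1}(M)$.
\end{lemma}

\begin{proof}
Let $f_i\to f$ in $C^3$. The metrics $g_i=f_ig_0$ are bi-Lipschitz to $g$ with constants tending to $1$, so their entropies converge to $h$. Suppose that $x_i\to x$ and $\xi_i\to\xi$. The $g_i$-rays from $x_i$ to $\xi_i$ are uniform quasi-geodesics for $g$, so by the Morse lemma every limit of them is the $g$-ray from $x$ to $\xi$. Thus their initial vectors converge. It follows that the differentials of the Busemann functions converge uniformly on $\tM\times\partial\tM$. Every weak limit of the normalised Patterson--Sullivan measures of $g_i$ therefore has the properties in fact (b) for $g$. By uniqueness, $u_{f_i}\to u_f$ pointwise. The convergence is uniform because the functions $\log u_{f_i}$ are uniformly Lipschitz.

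The second statement holds for smooth $f$ by Lemma \ref{sup}. The general case follows by approximating $f$ in $C^m$ by smooth functions and using the first statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal B$ be the closed ball of radius $r$ in the Banach space $\{w\in C^{m_0}(M):w(x_*)=0\}$. For $w\in\mathcal B$, define
$$
\mathcal K(w)=G-G(x_*),\quad\hbox{where}\quad G=(1-\epsilon^2\Delta)^{-1}(\log u_{1+w}-\psi).
$$
By Lemma \ref{continuity} and the Schauder estimates, $\mathcal K(\mathcal B)$ is bounded in $C^{m_0+1}(M)$, and so is relatively compact in $C^{m_0}(M)$. (This bound may depend on $M$ and $\epsilon$.) Since $\mathcal K$ is continuous into $C^0(M)$, it is then continuous into $C^{m_0}(M)$.

Suppose that $w\in\mathcal B$ satisfies $w=\tau\mathcal K(w)$ for some $\tau>0$. Then $f=1+w$ solves (\ref{E}) with $\theta=1/\tau$. The same two regularity statements show that $f\in C^m$ implies $f\in C^{m+1}$, so $f$ is smooth. By Lemma \ref{apriori}, $w$ is not on the boundary of $\mathcal B$.

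Now fix $\tau>0$. By Schauder's fixed point theorem, the composition of $\tau\mathcal K$ with the radial retraction onto $\mathcal B$ has a fixed point $w_\tau$. If $\tau\mathcal K(w_\tau)$ were outside $\mathcal B$, then $w_\tau$ would be a boundary point with $w_\tau=\tau'\mathcal K(w_\tau)$ for some $\tau'\in(0,\tau)$, which we have just excluded. Hence $w_\tau=\tau\mathcal K(w_\tau)$.

The functions $f_\tau=1+w_\tau$ are smooth solutions of (\ref{E}) with $\theta=1/\tau$. Each $\Lambda_l$ is finite, so by Proposition \ref{smooth} they are bounded in every $C^l(M)$, uniformly in $\tau$. Along some sequence $\tau\to+\infty$ they converge in $C^\infty(M)$ to a function $f$, and $\|f-1\|_{C^{m_0}}\leq2C_1\epsilon^{5/6}$. By (\ref{E}), the oscillation of $\log u_{f_\tau}-\psi$ is $O(1/\tau)$. Lemma \ref{continuity} now shows that $\log u_f-\psi$ is constant. Since $f$ is admissible, $g=fg_0$ is negatively curved, and by fact (c) its Margulis function is a constant multiple of $e^\psi$.
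\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take $\psi=0$ and $\Lambda=1$. For any $\epsilon>0$, (H1)--(H3) hold on a $C^{L+2}$ neighbourhood of the hyperbolic metric. We choose $\epsilon$ so small that the metric $g$ given by Theorem \ref{main} is strictly quarter-pinched. If $g$ is locally symmetric, it then has constant curvature, and so $g_0$ is locally conformally flat. For $n\geq3$ this fails on an open and dense set of metrics, namely those whose Weyl tensor (or Cotton tensor, if $n=3$) is not identically zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We smooth the given metric, as in \cite{bmr}, using the normalised Ricci flow $\partial_tg_t=-2(\Ric_{g_t}+(n-1)g_t)$. Let $E$ be the difference between the curvature tensor of $g_t$ and the tensor of constant curvature $-1$ formed from $g_t$. The reaction term in the evolution equation for the curvature vanishes when $E=0$. Hence, with norms and Laplacian taken in $g_t$,
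$$\partial_t|E|^2\leq\Delta|E|^2+C(n)|E|^2$$
as long as $|E|\leq1$. For small $\epsilon_1$, the maximum principle shows that the flow exists up to time $1$, with $|E|\leq C(n)\epsilon_1$. By Shi's estimates \cite{shi}, the metric at time $1$ satisfies (H3), with $\psi=0$, for some $\Lambda=\Lambda(n)$. Theorem \ref{main} applies to it if $\epsilon_1$ is small enough.

Finally, for each $n\geq4$ and each $\epsilon_1>0$, Gromov and Thurston \cite{gt} constructed a closed $n$-manifold which has a metric with sectional curvature in $[-1-\epsilon_1,-1]$ but no metric of constant curvature.
\end{proof}

\section{Translation surfaces}

We finish by returning to the setting of \cite{cp}. Let $X$ be a translation surface of genus at least two, with volume entropy $h$, and let $V(y,R)$ be the area of the ball of radius $R$ about $y$ in the universal cover $\widetilde X$. Colognese and Pollicott \cite[Section 6]{cp} showed that $V(y,R)\sim C(y)e^{hR}$ for some $C(y)>0$. Here a single singularity already prevents $C$ from being constant.

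\begin{prop}\label{trans}
Let $x$ be a singularity of cone angle $2\pi(k+1)$, where $k\geq1$. For all sufficiently small $s>0$, the mean value of $C$ on the circle of radius $s$ about $x$ is at most
$$\Big(1-\frac k{k+1}hs+h^2s^2\Big)C(x).$$
In particular, $C$ is not constant on any neighbourhood of $x$.
\end{prop}

\begin{proof}
Let $y$ lie on the circle and let $z\in\widetilde X\setminus\{x\}$. Let $\alpha$ be the minimum of $\pi$ and the angular distance at $x$ between the geodesics to $y$ and to $z$. Since $\widetilde X$ is a CAT(0) space, $d(y,z)\geq d(x,z)-s\cos\alpha$. For fixed $z$, the mean of $\cos\alpha$ over the circle is $-k/(k+1)$. Therefore, for $h<t\leq1/s$, the mean of $e^{-td(y,z)}$ over $y$ is at most
$$\Big(1-\frac k{k+1}ts+t^2s^2\Big)e^{-td(x,z)}.$$
The asymptotic formula for $V(y,R)$ shows that $(t-h)\int_{\widetilde X}e^{-td(y,z)}\,dz\to hC(y)$ as $t\searrow h$. The result follows by integrating our inequality over $z$, multiplying by $t-h$ and applying Fatou's lemma.
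\end{proof}

\begin{rem}
We close with three comments on Theorem \ref{main}.
\begin{enumerate}
\item
By fact (c), for the metrics in Corollaries \ref{cor1} and \ref{cor2} the number of geodesic arcs of length at most $R$ from $x$ to $y$ is asymptotic to $De^{hR}$, with $D$ independent of both $x$ and $y$. Large balls become equidistributed in $M$ with respect to the Riemannian volume. By (\ref{yue}), the mean curvature of the horospheres through any point has $\bar\mu_x$-average equal to $h$. None of these properties, therefore, characterises locally symmetric spaces.
\item
Some rigidity survives within the conformal class of a hyperbolic metric $g_0$. Suppose that $f$ is smooth, with $f(x_*)=1$ and $\|f-1\|_{C^{m_0}}\leq r$, and that $fg_0$ has constant Margulis function. Then Lemma \ref{apriori} applies with $\psi=0$, $\theta=0$ and every small $\epsilon$, and so $f=1$.
\item
We have not proved that the solution is unique up to scale in a general conformal class. Nor do we know whether, without the pinching hypothesis, every negatively curved metric is conformal to a negatively curved metric with constant Margulis function. For surfaces both statements hold, by uniformisation and the result of Knieper and Yue.
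\end{enumerate}
\end{rem}

\end{document}
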